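\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\HS}{\mathit{HS}}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
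\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title[GWP of the singular energy-critical SNLW]
{Global well-posedness of the singular energy-critical stochastic nonlinear wave equation\\ in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L71, 35R60, 60H15}

\begin{abstract}
We prove that the defocusing energy-critical stochastic nonlinear wave equation in four dimensions is globally well-posed in a singular regime, where the solution is only a distribution and the cubic nonlinearity is Wick renormalized. The result covers the forcing $\jb{\nabla}^{-\al}\xi$ for every $\al>\frac9{10}$ and Gaussian initial data of regularity above $-\frac1{10}$, both on $\T^4$ and, without any decay assumption, on $\R^4$. On $\T^4$ the solution grows at most polynomially in time. No invariant measure is used. By Gaussian isoperimetry and a counting argument, we construct a pathwise modification of the stochastic convolution which follows the potential generated by the solution and nearly vanishes where the solution concentrates.
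\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the defocusing cubic stochastic nonlinear wave equation (SNLW) on $\T^4=(\R/2\pi\Z)^4$ and on $\R^4$:
\begin{equation}\label{SNLW}
\begin{cases}
\dt^2u-\Delta u+u^3=\phi\xi\\
(u,\dt u)|_{t=0}=(u_0+\phi_0\xi_0,\;u_1+\phi_1\xi_1).
\end{cases}
\end{equation}
The unknown is real-valued, $\xi$ is a space-time white noise, $\xi_0,\xi_1$ are spatial white noises, and the three are independent. The pair $(u_0,u_1)$ lies in $\cH^1$, where $\cH^s=H^s\times H^{s-1}$. The linear operators $\phi,\phi_0,\phi_1$, any of which may vanish, set the roughness of the randomness. We construct global solutions when the randomness is so rough that $u$ is not a function.

We begin with the deterministic equation. Its conserved energy
\[
E(\vec u)=E(u,\dt u)=\int \tfrac12(\dt u)^2+\tfrac12|\nabla u|^2+\tfrac14u^4\,dx
\]
is invariant under the scaling $u\mapsto\lambda u(\lambda t,\lambda x)$, so the equation is energy-critical. Finite energy solutions are global and obey space-time bounds depending only on the energy; see \cite{Gri,SS,BG,Nak} for this theory in dimensions three and higher.

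We turn to the random problem. Put $\Box=\dt^2-\Delta$ and $S(t)=\sin(t|\nabla|)/|\nabla|$, and let
\[
\Psi(t)=\dt S(t)\phi_0\xi_0+S(t)\phi_1\xi_1+\int_0^tS(t-t')\phi\,\xi(dt')
\]
be the Gaussian linear solution, which we call the stochastic convolution. For random data without forcing, Pocovnicu \cite{Poc} and Oh and Pocovnicu \cite{OP} proved almost sure global well-posedness on $\R^4$ and $\T^4$ at every positive regularity. Brun, Li, and Liu \cite{BLL} proved global well-posedness of the forced equation on $\R^4$ for Hilbert--Schmidt operators $\phi\in\HS(L^2,L^2)$, and on $\T^4$ for Fourier multipliers $\phi\in\HS(L^2,H^s)$ with $s>-1$. For $\phi=\jb{\nabla}^{-\al}$ on $\T^4$, this means $\al>1$. Below the energy space, these results rest on the Gronwall argument of Burq and Tzvetkov \cite{BT}, which needs $\Psi\in L^1_tL^\infty_x$.

When $\al\le1$, the stochastic convolution is a distribution and the equation is singular. There is an extensive local theory for singular wave equations in dimensions two and three; see for example \cite{GKO,GKO2,OPTz,OWZ}. Global solutions are usually obtained from an invariant Gibbs measure, following Bourgain \cite{Bou}; see \cite{GKOT,BDNY}. Without such a measure, Gubinelli, Koch, Oh, and Tolomeo \cite{GKOT} treated the cubic equation on $\T^2$ by the $I$-method, with a double exponential bound, and Tolomeo \cite{Tol} treated it on $\R^2$. That equation is energy-subcritical, and the argument uses that the variance of $\Psi$ diverges only logarithmically. Forlano \cite{For} recently went beyond logarithmic divergence for the Benjamin--Bona--Mahony equation. We are not aware of a global result in the literature for an energy-critical wave equation with singular additive noise.

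We assume that
\begin{equation}\label{hyp}
\phi,\phi_1:L^2\to H^{\al}\quad\text{and}\quad\phi_0:L^2\to H^{\al+1}\quad\text{are bounded.}
\end{equation}
These operators need not be Fourier multipliers. Let $\rho\in C_c^\infty(\R^4)$ have integral one, and set $\rho_\eps=\eps^{-4}\rho(\cdot/\eps)$ and $c_\eps(t,x)=\E[(\rho_\eps*\Psi)(t,x)^2]$. The renormalized approximation of \eqref{SNLW} is
\begin{equation}\label{SNLWe}
\begin{cases}
\Box u^\eps+(u^\eps)^3-3c_\eps u^\eps=\rho_\eps*\phi\xi\\
(u^\eps,\dt u^\eps)|_{t=0}=\rho_\eps*(u_0+\phi_0\xi_0,\;u_1+\phi_1\xi_1).
\end{cases}
\end{equation}
For $\phi=\jb{\nabla}^{-\al}$ and $t>0$, the counterterm $c_\eps$ diverges like $\log\frac1\eps$ if $\al=1$ and like $\eps^{-2(1-\al)}$ if $\al<1$. As in \cite{Bou,DPD}, the limiting equation is written for $X=u-\Psi$:
\begin{equation}\label{eqX}
\begin{cases}
\Box X+\cN_{\bZ}(X)=0,\qquad \cN_{\bZ}(X):=X^3+3X^2Z_1+3XZ_2+Z_3,\\
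(X,\dt X)|_{t=0}=(u_0,u_1).
\end{cases}
\end{equation}
Here $\bZ=(Z_1,Z_2,Z_3)$ consists of the Wick powers $Z_k=\,:\!\Psi^k\!:$ of Lemma \ref{LEM:Z}. We understand \eqref{eqX} in its Duhamel form, in the space $\cX(I)$ defined by the norm
\[
\|X\|_{\cX(I)}=\|\vec X\|_{C(I;\cH^{7/10})}+\|X\|_{L^3(I;L^6)}.
\]

\begin{theorem}\label{THM:T}
Assume \eqref{hyp} on $\T^4$ with $\al>\frac9{10}$.

\smallskip\noindent
\textup{(i)} Almost surely, for every $(u_0,u_1)\in\cH^1(\T^4)$, equation \eqref{eqX} has a global solution $X$. For each $T>0$, it is the only solution in $\cX([0,T])$, and it depends continuously on $(u_0,u_1)$ in this space. Moreover,
\begin{equation}\label{growth}
\|\vec X(t)\|_{\cH^{7/10}}\le C\,E(u_0,u_1)^{1/2}+C_\omega(1+t)^{\gamma},\qquad t\ge0,
\end{equation}
where $C$ and $\gamma$ are deterministic and $C_\omega<\infty$ does not depend on $(u_0,u_1)$.

\smallskip\noindent
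\textup{(ii)} For each $(u_0,u_1)\in\cH^1(\T^4)$ and each $\rho$, the solutions $u^\eps$ of \eqref{SNLWe} are global. As $\eps\to0$, they converge in probability to $u=\Psi+X$ in $C([0,T];H^{-1/10}(\T^4))$ for every $T>0$.
\end{theorem}

Since \eqref{hyp} is stable under spatial localization, we also obtain a Euclidean result. It applies in particular to the translation invariant forcing $\jb{\nabla}^{-\al}\xi$.

\begin{theorem}\label{THM:R}
Let $\al>\frac9{10}$. Suppose that $\phi,\phi_1:L^2(\R^4)\to H^\al_\loc(\R^4)$ and $\phi_0:L^2(\R^4)\to H^{\al+1}_\loc(\R^4)$ are continuous, and let $(u_0,u_1)\in\cH^1_\loc(\R^4)$. Then the solutions $u^\eps$ of \eqref{SNLWe} on $\R^4$ are global and converge in probability in $C(\R_+;H^{-1/10}_\loc)$. The limit $u$ does not depend on $\rho$, and $X=u-\Psi\in C(\R_+;H^{7/10}_\loc)\cap L^3_\loc L^6_\loc$ solves \eqref{eqX}.
\end{theorem}

We now describe the proof. Let $\Psi_N$ be the part of $\Psi$ at frequency $N$; its size is about $N^{1-\al}$. If $X$ has energy $A^4$, then $X^2\Psi_N$ can have $L^2$ norm $A^2N^{1-\al}$, whereas the energy estimate absorbs only a total forcing of size $A^2$. This loss has two sources. The slowly varying part of $X^2$ is a potential, which changes the phase of $\Psi_N$. In addition, $X$ may concentrate at scale $N^{-1}$ or below, and the critical energy does not penalize this.

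We replace $\Psi_N$ by a field $w_N$ of the same size that deals with both. It approximately solves the linear equation with a potential $V\approx3X^2$, and it nearly vanishes on the space-time cells of side $N^{-1}$ where $X$ concentrates. Both $V$ and these cells depend on $\Psi_N$, so no independence is available. However, the energy bound limits the number of possibilities, at the required precision, to roughly $e^{\nu}$ with $\nu=A^4N^{9/5}$. Gaussian isoperimetry then handles all of them at once, at the price of shifting the white noise by a function of norm $\sqrt\nu$. In the equation, this shift is a forcing of size $N^{-\al}\sqrt\nu=A^2N^{9/10-\al}$, which is summable in $N$. This is Proposition \ref{PROP:key}, the main new step.

Linear evolutions adapted to a potential were introduced in the local theory by Bringmann \cite{Bri} and by Deng, Nahmod, and Yue \cite{DNY}. There the potential is independent of the high frequency randomness. Splitting a noise into a typical part and a Cameron--Martin part is a familiar device in rough path theory \cite{FO}. Our count of potentials is a variant of the approximation argument of Birman and Solomjak \cite{BS}, and our treatment of low-high products is a simple case of the paracontrolled approach of \cite{GKO2}. As in \cite{Poc,BLL}, energy bounds are turned into Strichartz bounds by perturbing the deterministic equation.

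We end with two remarks.

\begin{remark}
Whether the theory on $\T^4$ extends to a distribution-valued $\Psi$ is asked in \cite[Remark 1.4]{BLL}. It is answered negatively there for the class of all multipliers in $\HS(L^2,H^s)$, $s<-1$, on the basis of \cite{OOPTz}: that class contains multipliers whose Wick powers do not exist. Theorem \ref{THM:T} gives a positive answer for the standard fractional noises. Note that $\jb{\nabla}^{-\al}\in\HS(L^2,H^s)$ exactly when $s<\al-2$.
\end{remark}

\begin{remark}
We do not expect the exponent $\frac9{10}$ to be optimal. The only other defocusing energy-critical wave equation with a polynomial nonlinearity is the quintic equation in three dimensions. Our count of potentials does not reach its singular regime, which we leave open.
\end{remark}

\section{Preliminary results and lemmas}

Condition \eqref{hyp} weakens as $\al$ decreases, so we may assume that
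\[
\al=\tfrac9{10}+10\ka,\qquad 0<\ka\le\tfrac1{200}.
\]
We put $\sigma=1-\al=\frac1{10}-10\ka$ and $q=9/\ka$. Until Subsection \ref{SUB:R} we work on $\T^4$ with normalized measure, and we write $e_n=e^{in\cdot x}$ and $D_T=[0,T]\times\T^4$. For $T\ge1$, the notation $a\lea b$ means $a\le CT^cb$ with $C,c$ independent of $T$. Constants may depend on $\al$, on $\rho$, and on the operator norms in \eqref{hyp}.

The letters $N,M,K,\Lambda$ denote dyadic integers. We write $\pi_{\le r}$ for the sharp projection onto frequencies $|n|\le r$, and set $\pi_{>r}=1-\pi_{\le r}$, $\pi_1=\pi_{\le1}$, $\pi_N=\pi_{\le N}-\pi_{\le N/2}$ for $N\ge2$, and $\Psi_N=\pi_N\Psi$. The smooth analogue of $\pi_{\le r}$ is $P_{\le r}$. If $f$ has spatial frequencies in $\{|n|\le2N\}$, then Bernstein's inequality in $x$ and Sobolev's inequality on time intervals of length $N^{-1}$ give
\begin{equation}\label{sup}
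\|f\|_{L^\infty(D_T)}\les N^{5/q}\big(\|f\|_{L^q(D_T)}+N^{-1}\|\dt f\|_{L^q(D_T)}\big).
\end{equation}

\subsection{A lemma on Gaussian measures}

Let $\bg$ be a centered Gaussian vector in a real separable Banach space $\mathbb B$. Its Cameron--Martin space $\mathbb H$ consists of the vectors $\E[\eta\bg]$, with norm $\|\eta\|_{L^2(\Omega)}$, where $\eta$ ranges over the closure of $\{\ell(\bg):\ell\in\mathbb B^*\}$ in $L^2(\Omega)$. Its unit ball $\mathbb K$ is compact in $\mathbb B$, and
\begin{equation}\label{var}
\E[\ell(\bg)^2]=\sup_{h\in\mathbb K}\ell(h)^2,\qquad\ell\in\mathbb B^*.
\end{equation}
Borell's isoperimetric inequality \cite{Bor,Led} implies that, for closed $F\subset\mathbb B$ and $r\ge0$,
\begin{equation}\label{Borell}
\PP(\bg\in F)\ge\tfrac12\quad\Longrightarrow\quad\PP(\bg\notin F+r\mathbb K)\le e^{-r^2/2}.
\end{equation}

\begin{lemma}\label{LEM:G}
Let $p$ be a continuous seminorm on $\mathbb B$, let $\ell_1,\dots,\ell_J\in\mathbb B^*$, and let $\nu\ge J$. Outside an event of probability at most $2e^{-\nu}$, there is $h\in\mathbb H$ such that
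\[
\|h\|_{\mathbb H}\le4\sqrt\nu,\qquad p(\bg-h)\le2\,\E[p(\bg)],\qquad \ell_j(\bg-h)=0\quad(1\le j\le J).
\]
\end{lemma}

\begin{proof}
Let $(\eta_i)$ be an orthonormal basis of the span of the $\ell_j(\bg)$ in $L^2(\Omega)$. Put $h'=\sum_i\eta_i\E[\eta_i\bg]$ and $\bg'=\bg-h'$. Then $\bg'$ is a centered Gaussian vector independent of $h'$, and $\ell_j(\bg')=0$ almost surely. Its Cameron--Martin space is contained isometrically in $\mathbb H$ and is annihilated by each $\ell_j$.

Jensen's inequality gives $\E[p(\bg')]\le\E[p(\bg)]$, so $p(\bg')\le2\E[p(\bg)]$ with probability at least $\frac12$. By \eqref{Borell}, outside an event of probability $e^{-\nu}$ there is $h''$ in the Cameron--Martin space of $\bg'$ with $\|h''\|_{\mathbb H}\le\sqrt{2\nu}$ and $p(\bg'-h'')\le2\E[p(\bg)]$. By Gaussian concentration, $\|h'\|_{\mathbb H}=(\sum_i\eta_i^2)^{1/2}$ exceeds $\sqrt J+\sqrt{2\nu}$ with probability at most $e^{-\nu}$. Take $h=h'+h''$.
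\end{proof}

\subsection{Previous results on wave equations}

The Strichartz estimates on $\R^4$ (see \cite{KT}) and finite speed of propagation give
\begin{equation}\label{Str}
\|\vec v\|_{C_T\cH^1}+\|v\|_{L^3_TL^6}\lea\|\vec v(0)\|_{\cH^1}+\|\Box v\|_{L^1_TL^2}.
\end{equation}
The next lemma contains all that we use from the nonlinear theory.

\begin{lemma}\label{LEM:det}
Let $0<\tau\le T$. Suppose that $\vec v\in C_\tau\cH^1$, $v\in L^3_\tau L^6$, and
\[
\Box v+v^3=F,\qquad E(\vec v(0))^{1/2}+\|F\|_{L^1_\tau L^2}\le R.
\]
Then the following hold.

\smallskip\noindent
\textup{(i)} $\sup_{t\le\tau}E(\vec v(t))\les R^2$.

\smallskip\noindent
\textup{(ii)} Partition $\T^4$ into cubes $Q$ of side $2\pi/N$, and let $I\subset[0,\tau]$ be an interval of length at most $2\pi/N$. Then $\sum_Q\sup_{t\in I}\int_Qv(t)^4dx\les R^2$.

\smallskip\noindent
\textup{(iii)} $\|v\|_{L^3_\tau L^6}\le C(R,T)$.
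\end{lemma}

\begin{proof}
Since $v^3,F\in L^1_\tau L^2$, the global and local energy inequalities are justified by mollification. The global one gives (i). Let $E_Q$ be the energy in $Q$, and let $t_0=\inf I$. The local one gives
\[
\sup_{t\in I}E_Q(\vec v(t))\les E_{3Q}(\vec v(t_0))+\|F\|_{L^1(I;L^2(3Q))}^2.
\]
Summing over $Q$, with Minkowski's inequality for the last term, we obtain (ii).

For (iii) we use the following known fact on $\R^4$. For each $R'$ there are $\delta(R')>0$ and $C(R')$ such that, if the data have $\dot H^1\times L^2$ norm at most $R'$ and $\|F\|_{L^1L^2}\le\delta(R')$, then the solution is global and has $L^3L^6$ norm at most $C(R')$. This is the global space-time bound combined with long-time perturbation theory; see \cite[Lemmas 4.5 and 4.6]{Poc} and \cite[Section 2.2]{BLL}. Divide $[0,\tau]$ into $O_{R,T}(1)$ intervals of length at most one on which $F$ is sufficiently small. On each of them, cut off the periodic extensions of the data and of $F$ outside a fixed large ball. By (i), the fact just quoted applies with $R'=C(1+R)$. Finite speed of propagation then gives (iii).
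\end{proof}

\subsection{Regularity of the stochastic convolution and its Wick powers}

For $\mathbf h=(h_0,h_1,h_2)$ in $L^2\times L^2\times L^2(\R_+;L^2)$, let $\Gamma\mathbf h$ solve $\Box\Gamma\mathbf h=\phi h_2$ with data $(\phi_0h_0,\phi_1h_1)$. Then $\Psi_N$ is a centered Gaussian vector in $C^1([0,T];\pi_NL^2)$, whose Cameron--Martin unit ball is the image of the unit ball under $\pi_N\Gamma$. Denote its Cameron--Martin space by $\mathbb H_N$. By \eqref{hyp},
\begin{equation}\label{CM}
\|\vec h(0)\|_{\cH^1}+\|\Box h\|_{L^2(D_T)}\les N^{-\al}\|h\|_{\mathbb H_N}.
\end{equation}
Similarly, the linear energy estimate for $\Gamma\mathbf h$ in $\cH^{1+\al}$ shows that, for $t\le T$,
\begin{equation}\label{cov}
\E|\jb{\Psi(t),f}|^2\lea\|f\|_{H^{-1-\al}}^2,\qquad \E|\jb{\dt\Psi(t),f}|^2\lea\|f\|^2_{H^{-\al}}.
\end{equation}
Only \eqref{CM} and \eqref{cov} are used below. In particular, the domain $L^2$ in \eqref{hyp} may be replaced by any separable Hilbert space.

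For $k=1,2,3$ and a distribution $Z$ on $\T^4$, define the ($T$-dependent) norm
\[
\|Z\|_{\cZ_k}=\sum_NN^{-\frac k{10}+\ka}\Big(\|\pi_NZ\|_{L^\infty}+N\max_{|n|\le N/4}\|S(t)(e_n\pi_NZ)\|_{L^\infty(D_T)}\Big).
\]
For a time-dependent triple, put $\|\bZ\|_T=\sum_k\|Z_k\|_{L^4([0,T];\cZ_k)}$. To a centered Gaussian field $\psi$ with pointwise variance $c$ we associate the triple $(\psi,\psi^2-c,\psi^3-3c\psi)$. We call it $\bZ^\Lambda$ when $\psi=\pi_{\le\Lambda}\Psi$, and $\bZ^\eps$ when $\psi=\rho_\eps*\Psi$.

\begin{lemma}\label{LEM:Z}
There is a triple $\bZ$ such that, for every $T$, we have $\|\bZ^\Lambda-\bZ\|_T\to0$ almost surely as $\Lambda\to\infty$ and $\|\bZ^\eps-\bZ\|_T\to0$ in probability as $\eps\to0$. Moreover, there are a deterministic $c$ and an almost surely finite $C_\omega$ such that, for all $T\ge1$, $\Lambda$, and $N$,
\begin{equation}\label{Zbd}
\|\bZ^\Lambda\|_T\le C_\omega T^c,\qquad
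\|\Psi_N\|_{L^\infty(D_T)}+N^{-1}\|\dt\Psi_N\|_{L^2_TL^\infty}\le C_\omega T^cN^{\frac1{10}-\ka}.
\end{equation}
\end{lemma}

\begin{proof}
Let $a,b$ be the symbols of two of the regularizations. They are bounded and satisfy $|a(n)-1|+|b(n)-1|\les\delta^\ka\jb n^\ka$, where $\delta$ is the larger of their parameters $\eps$ or $\Lambda^{-1}$. We also allow $b=0$ with $\delta=1$. Let $\mathcal C$ be the covariance operator of $\Psi(t')$, where $t'\le T$. Wick's formula gives
\[
\E|\jb{Z_k^a(t')-Z_k^b(t'),f}|^2=k!\,\jb{\mathcal C^{\otimes k}F,F},
\]
where $F$ is the function on $(\T^4)^k$ with Fourier coefficients
\[
\widehat f(n_1+\dots+n_k)\Big(\prod_ja(-n_j)-\prod_jb(-n_j)\Big).
\]
By \eqref{cov}, $0\le\mathcal C\lea\jb\nabla^{-4+2\sigma}$, and this order is preserved by tensor powers. Recall that the convolution on $\Z^4$ of the sequences $\jb n^{-4+\beta_j}$ is $O(\jb n^{-4+\sum\beta_j})$ if $\beta_j>0$ and $\sum\beta_j<4$. The variance above is therefore $\lea\delta^{2\ka}\sum_n|\widehat f(n)|^2\jb n^{-4+2k\sigma+2\ka}$. If $|\widehat f|\le\ind_{|n|\le N}$, hypercontractivity yields
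\[
\|\jb{Z_k^a(t')-Z_k^b(t'),f}\|_{L^q(\Omega)}\lea\delta^\ka N^{k\sigma+\ka}\le\delta^\ka N^{\frac k{10}-9\ka}.
\]
Up to a factor $CT$, each of
\[
\pi_NZ(x),\qquad NS(t)(e_n\pi_NZ)(x),\qquad\dt S(t)(e_n\pi_NZ)(x)\qquad(|n|\le N/4)
\]
is the pairing of $Z$ with such an $f$. Using \eqref{sup}, and bounding the maximum in $n$ by the $\ell^q$ norm, we pass to the suprema at a cost $\lea N^{9/q}=N^\ka$. Summing in $N$, we find
\[
\E\|\bZ^a-\bZ^b\|_T\lea\delta^\ka.
\]
This proves both convergence claims, and also $\E\sup_\Lambda\|\bZ^\Lambda\|_T\lea1$. By \eqref{cov}, \eqref{sup}, and Bernstein's inequality, the left side of the second bound in \eqref{Zbd} has expectation $\lea N^{\sigma+\ka}$. Dividing by the claimed bounds with $c$ large, and summing the expectations over dyadic $N$ and $T$, we obtain \eqref{Zbd}.
\end{proof}

\section{Local theory of the renormalized equation}

In this section we show that \eqref{eqX} makes sense in $\cX$ and that its solutions are unique and stable. The definition of $\cZ_k$ gives, for $f$ with frequencies in $\{|n|\le r\}$, $r\le N/4$, and $s<2$,
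\begin{equation}\label{lowhigh}
\begin{split}
\|S(t)(f\,\pi_NZ)\|_{L^\infty(D_T)}&\le N^{-1+\frac k{10}-\ka}\|\widehat f\|_{\ell^1}\|Z\|_{\cZ_k}\\
&\les N^{-1+\frac k{10}-\ka}\jb r^{2-s}\|f\|_{H^s}\|Z\|_{\cZ_k}.
\end{split}
\end{equation}
For $f\in H^{k/5}$ and $Z\in\cZ_k\subset H^{-k/10}$, the product $fZ$ is the distribution $\varphi\mapsto\jb{Z,f\varphi}$. It equals $\sum_Nf\,\pi_NZ$.

\begin{lemma}\label{LEM:prod}
For $k=1,2,3$, we have
\[
\|fZ\|_{H^{-3/10}}+\|S(t)(fZ)\|_{L^3_TL^6}\lea\|f\|_{H^{k/5}}\|Z\|_{\cZ_k}.
\]
\end{lemma}

\begin{proof}
Normalize both norms on the right to be one, and let $r=N^{1/2}/4$. We have $\|(\pi_{>r}f)\pi_NZ\|_{L^2}\les N^{-\ka}$, so \eqref{Str} handles this part. For $N\ge2$, the product $(\pi_{\le r}f)\pi_NZ$ has frequencies $|n|\sim N$. For every $N$, its $H^{-3/10}$ norm is thus $\les N^{\frac{k-3}{10}-\ka}\le N^{-\ka}$. By \eqref{lowhigh} with $s=k/5$, its image under $S(t)$ is $O(N^{-\ka})$ in $L^\infty(D_T)$. Now sum in $N$.
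\end{proof}

The fractional Leibniz rule and the interpolation inequality $\|f\|_{W^{1/5,3}}^2\les\|f\|_{H^{2/5}}\|f\|_{L^6}$ give
\begin{equation}\label{bil}
\|XX'\|_{L^2_IH^{1/5}}\les\|X\|_{\cX(I)}\|X'\|_{\cX(I)}.
\end{equation}
Hence the Duhamel integral of $\cN_\bZ(X)$ lies in $\cX$ whenever $X\in\cX$ and $\|\bZ\|_T<\infty$.

\begin{proposition}\label{PROP:stab}
Let $0<\tau\le T$ and $R\ge1$. Let $X,X'\in\cX([0,\tau])$ solve \eqref{eqX} with triples $\bZ,\bZ'$ and with data in $\cH^1$. Suppose that $\|X\|_{\cX([0,\tau])}+\|\bZ\|_T\le R$, and put
\[
\delta=\|\bZ-\bZ'\|_T+\|\vec X(0)-\vec X'(0)\|_{\cH^1}.
\]
If $\delta\le\delta_0(R,T)$, then $\|X-X'\|_{\cX([0,\tau])}\le C(R,T)\delta$.
\end{proposition}

\begin{proof}
For an interval $I\subset[0,\tau]$, put $\mu(I)=\|X-X'\|_{\cX(I)}$. If $\mu(I)\le1$, then \eqref{Str}, Lemma \ref{LEM:prod}, \eqref{bil}, and H\"older's inequality in time give
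\begin{equation}\label{diff}
\begin{split}
&\Big\|\int_{I\cap[0,t]}S(t-t')\big(\cN_\bZ(X)-\cN_{\bZ'}(X')\big)(t')\,dt'\Big\|_{\cX([0,\tau])}\\
&\qquad\le C_T\big(\|X\|_{L^3_IL^6}^2+R^2|I|^{1/4}+\mu(I)^2\big)\mu(I)+C_TR^2\delta
\end{split}
\end{equation}
with $C_T\ge1$. Divide $[0,\tau]$ into $O_{R,T}(1)$ consecutive intervals $I_j$ on which the first two terms in the bracket add up to at most $(4C_T)^{-1}$. As long as $\mu([0,t])^2\le(4C_T)^{-1}$, the numbers $\mu_j=\mu(I_j\cap[0,t])$ satisfy
\[
\mu_j\le C(R,T)\delta+\frac12\sum_{i\le j}\mu_i.
\]
By induction on $j$, $\mu([0,t])\le C'(R,T)\delta$. For small $\delta$, continuity in $t$ extends this to $t=\tau$.
\end{proof}

We will obtain solutions as limits of solutions with regular triples.

\begin{lemma}\label{LEM:reg}
Suppose that $Z_1,Z_2,Z_3\in L^\infty(D_T)$ and $(u_0,u_1)\in\cH^1$. Then \eqref{eqX} has a unique solution with $\vec X\in C_T\cH^1$ and $X\in L^3_TL^6$.
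\end{lemma}

\begin{proof}
A contraction argument based on \eqref{Str} gives a unique local solution, which continues as long as its $L^3L^6$ norm is finite. The forcing $F=X^3-\cN_\bZ(X)$ satisfies $\|F(t)\|_{L^2}\le C_\bZ(1+E(\vec X(t))^{1/2})$. By Gronwall's inequality, $E(\vec X)$ and $\|F\|_{L^2}$ stay bounded. Lemma \ref{LEM:det}\,(iii) then bounds the $L^3L^6$ norm.
\end{proof}

\section{Modification of the stochastic convolution}

From now on, $A\in\{2^{10j}:j\ge1\}$ is a large parameter, and $A^4$ plays the role of the energy. We set
\[
K=A^{1/10},\qquad T=2\pi\lceil A^\theta\rceil.
\]
Only finitely many exponents $c$ are implicit in the symbols $\lea$ below, and they do not depend on $\theta$. We fix $\theta>0$ so small that each factor $CT^c$ is at most $K^{\ka/2}$ for large $A$.

An \emph{$M$-cell} is a cube of the partition of $D_T$ into space-time cubes of side $2\pi/M$. For $N>K$, let $\fB_N$ be the family of unions of at most $A^4N^{\frac75+\ka}$ $N$-cells. Let $\cV_N$ be the set of $V\in H^1(D_T)$ such that
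\begin{equation}\label{defV}
\begin{aligned}
&0\le V\le3N^2,&\qquad&\|V\|_{L^2(D_T)}\le A^2N^\ka,\\
&\|\nabla_{t,x}V\|_{L^2(D_T)}\le A^2N^{\frac9{10}+\ka},&&\|\nabla_{t,x}V\|_{L^{4/3}(D_T)}\le A^3N^{\frac1{10}+\ka}.
\end{aligned}
\end{equation}
These families are deterministic. We first count the potentials.

\begin{lemma}\label{LEM:net}
For large $A$ and $N>K$, there is a set $\cV_N'\subset\cV_N$ with at most $\exp(A^4N^{\frac95+\ka})$ elements such that each $V\in\cV_N$ is within distance $A^2N^{-\frac1{10}+2\ka}$ of $\cV'_N$ in $L^2(D_T)$.
\end{lemma}

\begin{proof}
Let $V_M$ be obtained by averaging $V$ over each $M$-cell. Put $W_1=V_1$ and $W_M=V_M-V_{M/2}$ for $2\le M\le N$. By Poincar\'e's inequality,
\[
\|V-V_N\|_{L^2}\les A^2N^{-\frac1{10}+\ka},\qquad\|W_M\|_{L^{4/3}}\les M^{-1}A^3N^{\frac1{10}+\ka}\quad(M\ge2).
\]
Round the values of $W_M$ towards zero to integer multiples of $\lambda_M=M^2N^{-\frac12+\ka}$, and call the result $\widetilde W_M$. For $M\ge2$,
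\[
\|W_M-\widetilde W_M\|_{L^2}^2\le\lambda_M^{2/3}\|W_M\|_{L^{4/3}}^{4/3}\les A^4N^{-\frac15+2\ka},
\]
and the number of $M$-cells on which $\widetilde W_M\ne0$ is
\[
\les M^5\lambda_M^{-4/3}\|W_M\|_{L^{4/3}}^{4/3}\les A^4MN^{4/5}.
\]
Both conclusions also hold for $M=1$, because $T\les A^4$. Thus $\sum_{M\le N}\widetilde W_M$ is within $CA^2N^{-\frac1{10}+\ka}\log N$ of $V$.

This function is specified by a list of $O(A^4N^{9/5})$ pairs, each consisting of a cell and an integer of size at most $3N^{5/2}$. There are at most $CTN^{15/2}\le N^8$ possible pairs. For each list that occurs, place one corresponding $V$ in $\cV_N'$.
\end{proof}

In the next proposition the null set does not depend on $V$ or $B$. They may therefore be chosen afterwards, in terms of the nonlinear solution. Let $\Pi$ be the sharp projection onto $\{N/4\le|n|\le2N\}$.

\begin{proposition}\label{PROP:key}
Almost surely, the following holds for all sufficiently large $A$ and all $N>K$. For every $V\in\cV_N$ and $B\in\fB_N$, there is $y\in H^2([0,T];\Pi L^2)$ such that $w=\Psi_N+y$ satisfies
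\begin{gather}
\|w\|_{L^\infty(D_T)}\le N^{\frac1{10}-5\ka},\qquad\|w\|_{L^\infty(B)}\le N^{-5\ka},\label{key1}\\
\|\vec y(0)\|_{\cH^1}+\|\Box y+Vw\|_{L^2(D_T)}\le A^2N^{-5\ka}.\label{key2}
\end{gather}
\end{proposition}

\begin{proof}
In the first three steps, $A$, $N$, $V\in\cV'_N$, and $B\in\fB_N$ are fixed.

\smallskip\noindent
\textbf{Step 1:} An adapted linear flow.

On the finite-dimensional space $\Pi L^2$, put $\sH(t)=\Pi(-\Delta+V(t))\Pi$. This operator is symmetric, $N^2/16\le\sH\le7N^2$, and $\dot\sH=\Pi(\dt V)\Pi$ is square integrable in time. For $f\in\mathbb B:=C^1([0,T];\pi_NL^2)$, define $g$ by the linear ordinary differential equation
\begin{equation}\label{ode}
\Box(g-f)=-\Pi(Vg)+\tfrac12\dot\sH\sH^{-1}\dt g,\qquad\vec g(0)=\vec f(0),
\end{equation}
whose unknown is $g-f\in H^2([0,T];\Pi L^2)$. The map $f\mapsto g$ is linear and continuous in the $C^1$ norm.

The last term of \eqref{ode} is included to make the flow bounded uniformly in $V$. Indeed, if $f\in\mathbb H_N$, then $\dt^2g+\sH g-\frac12\dot\sH\sH^{-1}\dt g=\Box f$. Since $\dt\sH^{-1}=-\sH^{-1}\dot\sH\sH^{-1}$, we get
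\[
\frac d{dt}\Big(\|g\|_{L^2}^2+\jb{\dt g,\sH^{-1}\dt g}\Big)=2\jb{\Box f,\sH^{-1}\dt g}.
\]
Together with \eqref{CM}, this gives
\begin{equation}\label{gbd}
N\|g(t)\|_{L^2}+\|\dt g(t)\|_{L^2}\lea N^{-\al}\|f\|_{\mathbb H_N},\qquad0\le t\le T.
\end{equation}

Let $m$ be a radial Fourier multiplier whose symbol takes values in $[0,1]$, equals one for $N/2\le|n|\le N$, vanishes outside $N/4\le|n|\le2N$, and has Lipschitz constant $O(N^{-1})$. Put $w[f]=mg$. Since $mf=f$ and $m\Pi=m$, equation \eqref{ode} yields
\begin{equation}\label{res}
r[f]:=\Box(w[f]-f)+Vw[f]=(Vm-mV)g+\tfrac12m\dot\sH\sH^{-1}\dt g.
\end{equation}

\smallskip\noindent
\textbf{Step 2:} Bounds in expectation.

Take $f=\Psi_N$. By \eqref{var} and \eqref{gbd}, the covariance operators of $g(t)$ and $\dt g(t)$ on $\Pi L^2$ have norms $\lea N^{-2-2\al}$ and $\lea N^{-2\al}$, respectively. Point evaluation on $\Pi L^2$ has norm $O(N^2)$. Hence the Gaussian variables $w[\Psi_N](t,x)$ and $N^{-1}\dt w[\Psi_N](t,x)$ have variance $\lea N^{2\sigma}$.

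The operator $Vm-mV$ has matrix entries $\widehat V(n-n')(m(n')-m(n))$. Computing Hilbert--Schmidt norms in the Fourier basis, we find
\[
\|(Vm-mV)\Pi\|_{\HS}\les N\|\nabla V(t)\|_{L^2},\qquad\|\dot\sH\sH^{-1}\|_{\HS}\les\|\dt V(t)\|_{L^2}.
\]
With the covariance bounds and \eqref{defV}, this gives
\[
\big(\E\|r[\Psi_N]\|^2_{L^2(D_T)}\big)^{1/2}\lea N^{-\al}\|\nabla_{t,x}V\|_{L^2(D_T)}\le A^2N^{\sigma-\frac1{10}+\ka}.
\]
Define a continuous seminorm on $\mathbb B$ by
\[
p(f)=\|w[f]\|_{L^q(D_T)}+N^{-1}\|\dt w[f]\|_{L^q(D_T)}+A^{-2}N^{\frac1{10}-\ka}\|r[f]\|_{L^2(D_T)}.
\]
We have shown that $\E[p(\Psi_N)]\lea N^\sigma$. Thus $2\E[p(\Psi_N)]\le N^{\frac1{10}-9\ka}$ for large $A$.

\smallskip\noindent
\textbf{Step 3:} Shifting the noise.

In each cell of $B$, choose $O(N^{3/10})$ points such that every $(t,x)$ in the cell satisfies
\[
|t-t_*|\le N^{-11/10},\qquad|x-x_*|\le N^{-21/20}
\]
for one of the chosen points $(t_*,x_*)$. Consider the linear functionals $w[f](t_*,x_*)$ and $\partial_{x_j}w[f](t_*,x_*)$, $1\le j\le4$. Their number is $O(A^4N^{\frac{17}{10}+\ka})$, which is less than
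\[
\nu:=A^4N^{\frac95+2\ka}.
\]
By Lemma \ref{LEM:G}, outside an event of probability $2e^{-\nu}$ there is $h\in\mathbb H_N$ with $\|h\|_{\mathbb H_N}\le4\sqrt\nu$ such that $f=\Psi_N-h$ is annihilated by these functionals and $p(f)\le N^{\frac1{10}-9\ka}$.

Put $w=w[f]$ and $y=w-\Psi_N=(w[f]-f)-h$. Then $\vec y(0)=-\vec h(0)$, and \eqref{res} gives $\Box y+Vw=r[f]-\Box h$. By \eqref{CM},
\begin{equation}\label{k1}
\|\vec y(0)\|_{\cH^1}+\|\Box y+Vw\|_{L^2(D_T)}\les N^{-\al}\sqrt\nu+A^2N^{-8\ka}\les A^2N^{-8\ka}.
\end{equation}
By \eqref{sup},
\begin{equation}\label{k2}
\|w\|_{L^\infty(D_T)}\les N^{\frac1{10}-8\ka}.
\end{equation}
Let $(t,x)\in B$, and let $(t_*,x_*)$ be as above. Since $w$ and $\nabla_xw$ vanish at $(t_*,x_*)$, Taylor's formula and Bernstein's inequality give
\[
|w(t_*,x)|\les N^{-\frac{21}{10}}N^2\|w\|_{L^\infty(D_T)}\les N^{-8\ka}.
\]
By H\"older's and Bernstein's inequalities,
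\[
|w(t,x)-w(t_*,x)|\les N^{-\frac{11}{10}(1-\frac1q)}N^{\frac4q}\|\dt w\|_{L^q(D_T)}\les N^{-8\ka}.
\]
This proves \eqref{key1}.

\smallskip\noindent
\textbf{Step 4:} The union bound.

There are $O(TN^5)$ $N$-cells. By Lemma \ref{LEM:net}, the set $\cV_N'\times\fB_N$ therefore has at most $e^{\nu/2}$ elements for large $A$. Step 3 succeeds for all of them outside an event of probability $2e^{-\nu/2}$. These probabilities are summable over $A$ and $N$. By the Borel--Cantelli lemma, almost surely no failure occurs once $A$ is large.

Finally, let $V\in\cV_N$ be arbitrary. Use the function $y$ constructed for $B$ and for a nearest $V'\in\cV'_N$. By \eqref{k2}, $\|(V-V')w\|_{L^2(D_T)}\les A^2N^{-6\ka}$. Together with \eqref{k1} for $V'$, this proves \eqref{key2}.
\end{proof}

\section{Proof of global well-posedness}

\subsection{Global well-posedness on $\T^4$}

We keep the parameters $A,K,T$ of the previous section. For $0\le\tau\le T$ and $N>K$, put
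\[
d_N(X,\tau)=\inf\big\{\|3X^2-V\|_{L^2(D_\tau\setminus B)}:V\in\cV_N,\ B\in\fB_N\big\}.
\]
The argument is a bootstrap. We first show that an energy bound makes $d_N$ small. We then use Proposition \ref{PROP:key} to recover the energy bound from the smallness of $d_N$.

\begin{lemma}\label{LEM:approx}
Let $A$ be large and $0<\tau\le T$. Suppose that $X=v+Y$ on $D_\tau$, where $v$ is as in Lemma \ref{LEM:det} with $R=A^2$, and
\begin{equation}\label{Yhyp}
\|Y\|_{L^\infty_\tau L^{20}}\le A^{1/5},\qquad\|\vec Y\|_{C_\tau\cH^{7/10}}\le A^2.
\end{equation}
Then $d_N(X,\tau)\lea A^2N^{-1/10}$ for every $N>K$.
\end{lemma}

\begin{proof}
In this proof, spatial norms are estimated uniformly in $t\in[0,\tau]$. By Lemma \ref{LEM:det}\,(i), $\|v\|_{L^4}\les A$ and $\|\nabla_{t,x}v\|_{L^2}\les A^2$.

Set $\widetilde Y=0$ if $N\le A^8$ and $\widetilde Y=P_{\le N^{1/3}}Y$ if $N>A^8$. In the first case, $\|Y\|_{L^4}\le A^{1/5}\le AN^{-1/10}$. In the second, interpolation between $L^2$ and $L^{20}$ gives
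\[
\|Y-\widetilde Y\|_{L^4}\les(A^2N^{-7/30})^{4/9}(A^{1/5})^{5/9}=AN^{-14/135}\le AN^{-1/10}.
\]
Thus $\widetilde X=v+\widetilde Y$ satisfies $\|\widetilde X\|_{L^4}\les A$ and
\begin{equation}\label{a1}
\|X^2-\widetilde X^2\|_{L^2}\les A^2N^{-1/10}.
\end{equation}
By \eqref{Yhyp} and Bernstein's inequality, we also have
\[
\|\nabla_{t,x}\widetilde Y\|_{L^2}\les A^2N^{1/10},\qquad\|\nabla_{t,x}\widetilde Y\|_{L^4}\les A^2N^{13/30}\ind_{N>A^8}\le AN^{9/10}.
\]

Let $b=N^{9/10}$ and $V=3\min(\widetilde X^2,b^2)$. Then $\|V\|_{L^2}\les A^2$ and $|\nabla_{t,x}V|\le6\min(|\widetilde X|,b)|\nabla_{t,x}\widetilde X|$. Consequently,
\begin{align*}
\|\nabla_{t,x}V\|_{L^2}&\les b\|\nabla_{t,x}v\|_{L^2}+\|\widetilde X\|_{L^4}\|\nabla_{t,x}\widetilde Y\|_{L^4}\les A^2N^{9/10},\\
\|\nabla_{t,x}V\|_{L^{4/3}}&\les\|\widetilde X\|_{L^4}\|\nabla_{t,x}\widetilde X\|_{L^2}\les A^3N^{1/10}.
\end{align*}
Extend $V$ by $V(t)=V(\tau)$ for $\tau\le t\le T$. Then $V\in\cV_N$.

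Let $B$ be the union of the $N$-cells $I\times Q$ such that
\[
\|v(t)\|_{L^4(Q)}>\tfrac14N^{-1/10}\quad\text{for some }t\in I\cap[0,\tau].
\]
By Lemma \ref{LEM:det}\,(ii), there are $O(A^4N^{2/5})$ such cells for each $I$. There are $O(TN)$ intervals $I$, so $B\in\fB_N$.

Consider a cell $I\times Q$ outside $B$ and a time $t\in I\cap[0,\tau]$. Since $Q$ has measure $N^{-4}$, the mean $v_Q$ of $v(t)$ over $Q$ satisfies $|v_Q|\le b/4$. Hence $|v|\le2|v-v_Q|$ wherever $|v|>b/2$. The scale-invariant Sobolev--Poincar\'e inequality on $Q$ gives
\begin{equation}\label{a2}
\int_Qv^4\ind_{|v|>b/2}\,dx\les\|v-v_Q\|_{L^4(Q)}^4\les\|v\|_{L^4(Q)}^2\|\nabla v\|_{L^2(Q)}^2\les N^{-1/5}\|\nabla v\|_{L^2(Q)}^2.
\end{equation}
We also have the pointwise bound
\[
|3\widetilde X^2-V|\le3\widetilde X^2\ind_{|\widetilde X|>b}\les v^2\ind_{|v|>b/2}+b^{-1}|\widetilde Y|^3,
\]
and the last term has $L^2$ norm $O(A^{3/5}N^{-9/10})$. Summing \eqref{a2} over $Q$, integrating in time, and using \eqref{a1}, we obtain $\|3X^2-V\|_{L^2(D_\tau\setminus B)}\lea A^2N^{-1/10}$.
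\end{proof}

Let $X^\Lambda$ be the global solution of \eqref{eqX} with triple $\bZ^\Lambda$, given by Lemma \ref{LEM:reg}. We now bound it uniformly in $\Lambda$.

\begin{proposition}\label{PROP:apriori}
There are an absolute constant $c_0>0$ and an almost surely finite $A_0(\omega)$ with the following property. If $A\ge A_0(\omega)$, $E(u_0,u_1)\le c_0A^4$, and $\Lambda>K$, then
\[
\|\vec X^\Lambda\|_{C_T\cH^{7/10}}\le A^2,\qquad\|X^\Lambda\|_{L^3_TL^6}\le C(A).
\]
\end{proposition}

\begin{proof}
Fix $\omega$ for which \eqref{Zbd} and Proposition \ref{PROP:key} hold. In this proof, the constants in $\lea$ may depend on $\omega$ through \eqref{Zbd}. They do not depend on $A$, $N$, $\Lambda$, $\tau$, or the data. We write $X=X^\Lambda$ and $Z_k=Z_k^\Lambda$, so that all sums over $N$ are finite. Define
\[
\Theta(\tau)=\max\Big\{A^{-1}\|X\|_{C_\tau L^4},\ A^{-2}\|\vec X\|_{C_\tau\cH^{7/10}},\ \max_{K<N\le\Lambda}A^{-2}N^{\frac1{10}-\ka}d_N(X,\tau)\Big\}.
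\]
This function is continuous on $[0,T]$, because $\vec X\in C_T\cH^1$ and the elements of each $\cV_N$ are uniformly bounded. If $c_0$ is small, then $\Theta(0)\le\frac12$. We claim that, for large $A$,
\begin{equation}\label{boot}
\Theta(\tau)<1\quad\Longrightarrow\quad\Theta(\tau)\le\tfrac12.
\end{equation}
Fix $\tau>0$ with $\Theta(\tau)<1$. Time norms below are taken over $[0,\tau]$.

\smallskip\noindent
\textbf{Step 1:} The term $3X^2Z_1$.

For $K<N\le\Lambda$, choose $V\in\cV_N$ and $B\in\fB_N$ with
\[
\|3X^2-V\|_{L^2(D_\tau\setminus B)}\le A^2N^{-\frac1{10}+\ka}.
\]
Let $y_N$ and $w_N=\Psi_N+y_N$ be given by Proposition \ref{PROP:key}, and put
\[
G_N=\Box y_N+3X^2w_N=(\Box y_N+Vw_N)+(3X^2-V)w_N.
\]
For the first term we use \eqref{key2}. For the second we use \eqref{key1}, separately outside $B$ and on $B$, noting that $\|3X^2-V\|_{L^2(D_\tau)}\lea A^2N^\ka$. The result is
\[
\|\vec y_N(0)\|_{\cH^1}+\|G_N\|_{L^1L^2}\lea A^2N^{-4\ka}.
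\]
Since $\Box y_N=G_N-3X^2w_N$, it follows from \eqref{Str}, \eqref{key1}, and \eqref{Zbd} that
\[
\|\vec y_N\|_{L^\infty\cH^1}\lea A^2N^{\frac1{10}-\ka},\qquad\|y_N\|_{L^\infty(D_\tau)}\lea N^{\frac1{10}-\ka}.
\]
The function $y_N$ has frequencies $|n|\sim N$. Therefore $\|\vec y_N\|_{L^\infty\cH^{7/10}}\lea A^2N^{-1/5}$ and
\[
\|y_N\|_{L^\infty L^{20}}\lea\big(A^2N^{-\frac9{10}-\ka}\big)^{\frac1{10}}\big(N^{\frac1{10}-\ka}\big)^{\frac9{10}}=A^{1/5}N^{-\ka}.
\]

The low frequencies are removed by mollifying in time. Fix $\varphi\in C_c^\infty((0,1))$ with integral one, and put
\[
y_\flat(t)=-\int_0^1\varphi(s)\,\pi_{\le K}\Psi(t+K^{-4}s)\,ds.
\]
By \eqref{Zbd} on $[0,T+1]$,
\[
\|\pi_{\le K}\Psi+y_\flat\|_{L^\infty(D_\tau)}\lea K^{-2}K^{11/10},\qquad\|\nabla_{t,x}^jy_\flat\|_{L^\infty(D_\tau)}\lea K^{4j+\frac1{10}}\quad(0\le j\le2).
\]
Recall that $K^{10}=A$. Summing these estimates, we see that $y=y_\flat+\sum_{K<N\le\Lambda}y_N$ solves
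\begin{equation}\label{eqy}
\Box y=-3X^2(Z_1+y)+G,
\end{equation}
where
\begin{equation}\label{ybd}
\begin{split}
\|\vec y(0)\|_{\cH^1}+\|G\|_{L^1L^2}+\|\vec y\|_{L^\infty\cH^{7/10}}&\lea A^2K^{-\ka},\\
\|y\|_{L^\infty L^{20}}&\lea A^{1/5}K^{-\ka}.
\end{split}
\end{equation}

\smallskip\noindent
\textbf{Step 2:} The terms $3XZ_2$ and $Z_3$.

Let $\zeta$ have zero initial data and solve
\[
\Box\zeta=-\sum_{N>A^5}\Big(3(\pi_{\le N^{2/7}}X)\,\pi_NZ_2+\pi_NZ_3\Big).
\]
By Duhamel's formula and \eqref{lowhigh} with $s=\frac7{10}$,
\begin{equation}\label{z1}
\|\zeta\|_{L^\infty(D_\tau)}\lea\sum_{N>A^5}\big(A^2N^{-\frac45+\frac27\cdot\frac{13}{10}}+N^{-\frac7{10}}\big)\les A^2(A^5)^{-3/7}=A^{-1/7}.
\end{equation}
The $N$th summand of $\Box\zeta$ has frequencies $|n|\sim N$, and $\|X\|_{L^\infty L^2}\le A$. Hence
\begin{equation}\label{z2}
\|\vec\zeta\|_{L^\infty\cH^{7/10}}\lea\sum_{N>A^5}N^{-\frac3{10}}\big(AN^{\frac15}+N^{\frac3{10}-\ka}\big)\les A.
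\end{equation}
We can write
\begin{equation}\label{eqz}
\Box\zeta=-3XZ_2-Z_3+G'
\end{equation}
with
\[
G'=3X\,\pi_{\le A^5}Z_2+\pi_{\le A^5}Z_3+3\sum_{N>A^5}(\pi_{>N^{2/7}}X)\,\pi_NZ_2.
\]
Since $\|\pi_{>N^{2/7}}X\|_{L^\infty L^2}\le A^2N^{-1/5}$, we have
\begin{equation}\label{z3}
\|G'\|_{L^1L^2}\lea A(A^5)^{\frac15-\ka}+(A^5)^{\frac3{10}}+\sum_{N>A^5}A^2N^{-\ka}\les A^{2-5\ka}.
\end{equation}

\smallskip\noindent
\textbf{Step 3:} The finite energy remainder.

Put $Y=y+\zeta$ and $v=X-Y$. The function $Y$ has finitely many Fourier modes, each in $H^2([0,\tau])$. Thus $\vec v\in C_\tau\cH^1$ and $v\in L^3_\tau L^6$. Equations \eqref{eqX}, \eqref{eqy}, and \eqref{eqz} give $\Box v=-X^3+3X^2y-G-G'$. Expanding $v^3=(X-Y)^3$, we see that the term $3X^2y$ cancels:
\[
\Box v+v^3=F,\qquad F=-3X^2\zeta+3XY^2-Y^3-G-G'.
\]
By \eqref{ybd}, \eqref{z1}, and \eqref{z2},
\begin{equation}\label{Ybd}
\|Y\|_{L^\infty L^{20}}\lea A^{1/5}K^{-\ka},\qquad\|\vec Y(0)\|_{\cH^1}+\|\vec Y\|_{L^\infty\cH^{7/10}}\lea A^2K^{-\ka}.
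\end{equation}
In particular, \eqref{Yhyp} holds for large $A$. By H\"older's inequality, \eqref{ybd}, \eqref{z1}, and \eqref{z3},
\[
\|F\|_{L^1L^2}\lea A^{2-\frac17}+A^{\frac75}+A^{\frac35}+A^2K^{-\ka}+A^{2-5\ka}\les A^2K^{-\ka}.
\]
It follows that, for $A\ge A_0(\omega)$,
\[
E(\vec v(0))^{1/2}+\|F\|_{L^1L^2}\le Cc_0^{1/2}A^2
\]
with an absolute constant $C$. Choose $c_0$ small. Then Lemma \ref{LEM:det}\,(i) and \eqref{Ybd} show that the first two entries of $\Theta(\tau)$ are at most $\frac12$. By Lemma \ref{LEM:approx}, the third is $\lea K^{-\ka}$, and so it is also at most $\frac12$. This proves \eqref{boot}.

By continuity, $\Theta(T)\le\frac12$, which gives the first asserted bound. We may now carry out the decomposition with $\tau=T$. Lemma \ref{LEM:det}\,(iii) for $v$ and \eqref{Yhyp} for $Y$ give the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:T}]
Work on an event of full probability on which Proposition \ref{PROP:apriori} holds and $\|\bZ^\Lambda-\bZ\|_T\to0$ for every $T$. This event does not depend on the data. Given $(u_0,u_1)\in\cH^1$ and $t\ge0$, let $A$ be the smallest power of $2^{10}$ such that
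\[
A\ge\max\Big\{A_0(\omega),\ \big(E(u_0,u_1)/c_0\big)^{1/4},\ (1+t)^{1/\theta}\Big\}.
\]
Then $T\ge t$, and the solutions $X^\Lambda$, $\Lambda>K$, are bounded in $\cX([0,T])$. By Proposition \ref{PROP:stab}, they form a Cauchy sequence. By the estimate \eqref{diff}, the limit $X$ solves \eqref{eqX}. Proposition \ref{PROP:stab} also gives uniqueness and continuous dependence. Since $t$ is arbitrary, $X$ is global, and the bound $\|\vec X(t)\|_{\cH^{7/10}}\le A^2$ implies \eqref{growth}. This proves (i).

The function $u^\eps$ solves \eqref{SNLWe} if and only if $X^\eps=u^\eps-\rho_\eps*\Psi$ solves \eqref{eqX} with triple $\bZ^\eps$ and data $\rho_\eps*(u_0,u_1)$. It is therefore global by Lemma \ref{LEM:reg}. Proposition \ref{PROP:stab} requires a bound on only one of the two solutions. Applying it to $X$ and $X^\eps$, and using Lemma \ref{LEM:Z}, we find that $X^\eps\to X$ in probability in $\cX([0,T])$. Finally, \eqref{Zbd} shows that $\Psi\in C_TH^{-1/10}$ almost surely, so $\rho_\eps*\Psi\to\Psi$ in that space. This proves (ii).
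\end{proof}

\subsection{Global well-posedness on $\R^4$}\label{SUB:R}

We reduce the problem to the torus by finite speed of propagation, in the direction opposite to that in \cite{OP,BLL}.

\begin{proof}[Proof of Theorem \ref{THM:R}]
Let $\lambda\ge1$ be so large that $\rho$ is supported in $\{|x|\le\lambda/2\}$, and let $\eps\le1$. Choose $\chi\in C_c^\infty(\{|x|<3\lambda\})$ equal to one on $\{|x|\le5\lambda/2\}$. Regard $\chi u_0$, $\chi u_1$, and the values of the operators $\chi\phi$, $\chi\phi_0$, $\chi\phi_1$ as functions on $(\R/2\pi\lambda\Z)^4$.

The scaling $u\mapsto\lambda u(\lambda t,\lambda x)$ turns the resulting periodic problem into one on $\T^4$. It preserves the form of \eqref{SNLWe}, including the relation between the counterterm and the variance, with $\eps$ replaced by $\eps/\lambda$. The rescaled operators satisfy \eqref{hyp} with domain $L^2(\R^4)$. As noted after \eqref{cov}, Theorem \ref{THM:T} applies to them.

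Consider the cone $\mathcal C_\lambda=\{t\ge0,\ |x|+t<2\lambda\}$. By finite speed of propagation, the mollified stochastic convolution of the periodic problem agrees on $\mathcal C_\lambda$ with $\rho_\eps*\Psi$. Hence the counterterms and the Wick powers also agree there. Finite speed of propagation for \eqref{eqX} with bounded triples shows that the periodic solutions for different $\lambda$ agree on the smaller cone. They therefore define the global solution $u^\eps$ on $\R^4$.

Every compact subset of $\R_+\times\R^4$ lies in some $\mathcal C_\lambda$, and the products in \eqref{eqX} are local. The convergence of $u^\eps$ and the stated properties of its limit now follow from Theorem \ref{THM:T}.
\end{proof}

\end{document}
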